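\documentclass[12pt]{amsart}
\usepackage{fullpage}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{algorithm,algorithmic}
\usepackage[colorlinks,citecolor=blue,linkcolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Qb}{\overline{\mathbb{Q}}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\HH}{\mathrm{H}}
\newcommand{\RR}{\mathrm{R}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\poly}{\mathrm{poly}}
\newcommand{\Gal}{\mathrm{Gal}}

\begin{document}

\title{Counting points on surfaces with Belyi covers}
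\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Saxena and Venkatesh showed that the local zeta functions of a fixed smooth, projective surface over a number field can be computed in randomised polynomial time. We give a short proof, with a deterministic algorithm. The Galois action on cohomology is read off from a fibre of a Belyi cover, and that fibre is found by linear algebra on holomorphic differentials.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Main result}
Fix a smooth, projective, geometrically integral surface $\cX$ over a number field $K$. Let $X/\FF_q$ be its reduction at a prime $\mathfrak p$ of good reduction. The zeta function of $X$ factors as
$$
Z(X/\FF_q,T)=\exp\Big(\sum_{j\geq1}\#X(\FF_{q^j})\frac{T^j}{j}\Big)=\prod_{i=0}^4P_i(T)^{(-1)^{i+1}},
$$
where $P_i\in\Z[T]$ is the reversed characteristic polynomial of geometric Frobenius on $\ell$-adic cohomology in degree $i$. We give a new proof of the main theorem of Saxena and Venkatesh \cite{SV}, without their use of randomness.

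\begin{theorem}
There is a deterministic algorithm that, given $\mathfrak p$, computes $Z(X/\FF_q,T)$ in time polynomial in $\log q$.
\end{theorem}

\begin{remark}
The full statement is Theorem~\ref{thm:main}. As in \cite{SV}, it includes the computation of the Galois modules $\HH^i(\cX_{\overline K},\mu_\ell)$ in time polynomial in $\ell$. Since $\cX$ is fixed, a finite amount of data depending only on $\cX$, such as some integral monodromy matrices, is built into the algorithm.
\end{remark}

\subsection{Motivation}
The theorem was conjectured by Couveignes and Edixhoven \cite[Epilogue]{CE}. It is a case of a question of Serre \cite[Preface]{Serre}, who asks whether the points modulo $p$ of any fixed scheme of finite type over $\Z$ can be counted in time polynomial in $\log p$. One reason to want a simpler proof is to see what is special to surfaces. For point counting nothing is, and Appendix~\ref{app:higher} answers Serre's question in every dimension.

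\subsection{Prior work \& special cases}
Curves and abelian varieties were treated by Schoof \cite{Schoof} and Pila \cite{Pila}, who compute modulo many small primes $\ell$ and apply the Chinese remainder theorem. In higher degrees, \'etale cohomology modulo $\ell$ is computable by \cite{PTvL,MO}, with no polynomial bound on the time. The plan of fibring a surface in curves, and the method of combining approximations with height bounds, come from \cite{CE}. Edixhoven, de Jong and Schepers \cite{EdJS} proposed to use heights of covers with fixed branch locus for this problem, and Javanpeykar \cite{Jav} bounded the Faltings height of such covers. Levrat \cite{Lev} computes the cohomology of a sheaf on a curve through cocycles on the group of a finite cover, as we do.

\subsection{Obstructions in the prior techniques}
The closest work is \cite{SV}. There the essential part of $\HH^2$ is located in the $\ell$-torsion of the Jacobian of a curve of genus $\poly(\ell)$. This torsion group is exponentially large, so the relevant subspace has to be isolated inside it. That takes equations for the generic Jacobian of a Lefschetz pencil, Puiseux expansions of its torsion, a big monodromy theorem, point counting and random divisors modulo an auxiliary prime, Hensel lifting, and Arakelov intersection theory to bound the heights of the lifted divisors. Our proof uses none of these steps.

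\subsection{Proof ideas}
After fibring the surface, we need $\HH^1$ of a sheaf of bounded rank on a curve. By Belyi's theorem the curve may be taken to be the line with three punctures. All cocycles of its fundamental group then factor through one quotient $G$ of order $\poly(\ell)$, and the Galois action on them is determined by the actions on $G$ and on a stalk. The stalk is itself the first cohomology of a fixed curve, so it is handled in the same way.

It remains to compute the Galois action on $G$. Now $G$ is a fibre of a Belyi cover $t\colon Y\to\PP^1$ defined over $\Q$. We label the points of this fibre by the values of $\omega/dt$, for a holomorphic differential $\omega$ defined over $\Q$. The labels are approximated by least squares, with Harnack's inequality controlling the error. Their heights are small by Bost's lower bound for the Faltings height, so they can be recovered exactly.

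That a torsion class gives a cover of polynomial degree is noted, as a heuristic for height bounds, in \cite[\S4.4]{SV}. Our height argument is a variant of the Wronskian estimate in \cite{Jav}, with Lemma~\ref{lem:integral} in the role of Lenstra's bound for the different. Linear algebra on local expansions is used to compute Belyi maps in \cite{KMSV}, without a running time analysis, and harmonic functions on surfaces in \cite{NO}. Lemma~\ref{lem:harnack} is in the spirit of Merkl's estimate for Green's functions in \cite{CE}.

\subsection{Leitfaden}
Section~\ref{sec:prelim} fixes the language. Section~\ref{sec:sub} gives the algorithm for the Galois action on $G$. It is applied to curves in Section~\ref{sec:cover} and to surfaces in Section~\ref{sec:main}. Section~\ref{sec:comp} proves the height and error estimates, and can be read directly after Section~\ref{sec:sub}. Appendix~\ref{app:zeta} recovers the zeta function. Appendix~\ref{app:higher} is not needed for the main theorem.

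\section{Cohomological preliminaries}\label{sec:prelim}

We fix $K\subset\Qb\subset\CC$ and put $\Gamma=\Gal(\Qb/\Q)$. Varieties are over $\Q$ and need not be connected. ``Almost all'' means all but finitely many. Algorithms are deterministic, and time is counted in bit operations.

\subsection{Galois modules}
To \emph{compute} an action of $\Gamma$ on a finite set or vector space is to output a finite Galois extension $L=\Q(\xi)\subset\CC$ through which it factors, the automorphisms of $L$, and the permutation or matrix by which each one acts. Here $\xi$ is given by its minimal polynomial and an isolating approximation.

\begin{theorem}[Landau]\label{thm:landau}
Given a nonzero $P\in\Q[x]$, one can compute its splitting field $L$, its roots in $L$ and the group $\Gal(L/\Q)$, in time polynomial in $[L:\Q]$ and the bit size of $P$.
\end{theorem}
\begin{proof}
See \cite{Landau} and \cite[\S3]{Lenstra}.
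\end{proof}

Complex roots of rational polynomials can also be isolated and approximated in polynomial time. Hence a bounded number of computed actions can be put over a common field, which may be taken to contain $K$ and $e^{2\pi i/\ell}$.

\begin{definition}
A \emph{system} is a finitely generated abelian group $H$ with a continuous linear action of $\Gamma$ on $H/\ell H$ for almost all primes $\ell$. A \emph{morphism} of systems is a homomorphism that is equivariant modulo almost all $\ell$. A system is \emph{tractable} if there is an algorithm that, for almost all $\ell$, computes the action on $H/\ell H$ in time $\poly(\ell)$, in the basis coming from a fixed basis of $H$ modulo torsion.
\end{definition}

\begin{lemma}\label{lem:closure}
Finite direct sums, duals and Tate twists of tractable systems are tractable. If $H\to H'$ is a morphism with finite kernel and $H'$ is tractable, then so is $H$.
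\end{lemma}
\begin{proof}
For the first claim, pass to a common field. For the second, the morphism is given modulo torsion by a fixed integer matrix with independent columns. The columns remain independent modulo almost all $\ell$, and we restrict the action to their span.
\end{proof}

\subsection{Sheaves and fibrations}\label{subsec:fib}
A \emph{sheaf system} on a smooth variety $W$ is a local system $\cF$ of finitely generated abelian groups on $W(\CC)$ together with, for almost all $\ell$, a locally constant \'etale sheaf $\cF_\ell$ on $W$ that is identified with $\cF/\ell\cF$ on $W(\CC)$. For almost all $\ell$, neither the stalks nor the cohomology groups of $\cF$ have $\ell$-torsion. Artin's comparison theorem \cite[XVI.4]{SGA4} then gives
$$
\HH^i(W(\CC),\cF)\otimes\FF_\ell=\HH^i(W_{\Qb},\cF_\ell).
$$
We write $\HH^i(W,\cF)$ for the resulting system, and $\HH^i(W)$ if $\cF=\Z$. We call $\cF$ \emph{tractable} if $\HH^0(Z,\cF)$ is tractable for each finite set $Z$ of closed points of $W$. The constant sheaf $\Z$ is tractable, because $\Gamma$ acts on $\HH^0(Z)$ by permuting the fixed finite set $Z(\Qb)$.

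A \emph{curve fibration} is a morphism $f\colon W\to W'$ of smooth varieties obtained from a smooth projective relative curve by removing a divisor that is finite \'etale over $W'$ and meets every component of every fibre. The fibres may be disconnected. Every integral variety of dimension $n\geq1$ has a dense open subset with a curve fibration over an open subset of $\mathbb A^{n-1}$. Indeed, its function field is that of a smooth affine curve over $\Q(t_1,\dots,t_{n-1})$, and we can spread out this curve and its compactification.

By Ehresmann's theorem, a curve fibration is a fibre bundle on complex points. Its fibres have the homotopy type of finite graphs. So the $\RR^if_*\cF$ are local systems, commute with base change, and vanish for $i>1$. By the comparison theorem for $\RR^if_*$ they are sheaf systems, and
\begin{equation}\label{eq:stalk}
\HH^0(Z,\RR^if_*\cF)=\HH^i(f^{-1}(Z),\cF).
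\end{equation}

\subsection{The line with three punctures}
Let $U=\PP^1_\Q\setminus\{1,-1,\infty\}$, with coordinate $t$.

\begin{theorem}[Belyi]\label{thm:belyi}
Every smooth curve over $\Q$ has a dense open subset with a finite \'etale morphism to $U$ defined over $\Q$.
\end{theorem}
\begin{proof}
Take any finite map from the compactified curve to $\PP^1_\Q$. The construction in \cite{Belyi} composes it with an element of $\Q(t)$ so that all branch values lie among three rational points.
\end{proof}

The group $\Pi=\pi_1^{\text{\'et}}(U_{\Qb},0)$ is free profinite on loops $\gamma_1,\gamma_2$ around $1$ and $-1$. The rational point $0$ gives a splitting $\pi_1^{\text{\'et}}(U,0)=\Pi\rtimes\Gamma$. A finite locally constant sheaf on $U$ corresponds to its stalk $M$ at $0$, which is a $\Pi\rtimes\Gamma$-module. Its first cohomology on $U_{\Qb}$ is $\HH^1(\Pi,M)$, and $\sigma\in\Gamma$ acts on a cocycle $c$ by
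\begin{equation}\label{eq:action}
(\sigma c)(\gamma)=\sigma\big(c(\sigma^{-1}(\gamma))\big).
\end{equation}

\section{Essential subroutines}\label{sec:sub}

Call a finite quotient $G$ of $\Pi$ \emph{stable} if its kernel is preserved by $\Gamma$, so that $\Gamma$ acts on $G$ by automorphisms. As an input, $G$ is given by its multiplication table and the images of $\gamma_1,\gamma_2$.

\begin{theorem}\label{thm:core}
The action of $\Gamma$ on a stable quotient $G$ can be computed in time $\poly(\#G)$.
\end{theorem}

We describe the algorithm here and bound its running time in Section~\ref{sec:comp}. The kernel of $\Pi\to\Pi^{\mathrm{ab}}\otimes\Z/4=(\Z/4)^2$ is characteristic. Replacing $G$ by the image of $\Pi$ in $G\times(\Z/4)^2$, we may therefore assume that this map factors through $G$. Put $d=\#G$.

\subsection{Labelling a fibre}\label{subsec:label}
Let $\Pi$ act on $G$ by left translation. Then $G$ is a $\Pi\rtimes\Gamma$-set, so it defines a geometrically connected \'etale cover of $U$ over $\Q$, of degree $d$. Let $t\colon Y\to\PP^1_\Q$ be its smooth compactification and $g$ the genus of $Y$. By construction, $t^{-1}(0)=G$ as $\Gamma$-sets. In particular the identity of $G$ is a rational point $y_0$.

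Let $V_\Q=\HH^0(Y,\Omega^1)$. Give $V=V_\Q\otimes\CC$ the inner product $\langle\omega,\eta\rangle=\frac{i}{2\pi}\int_{Y(\CC)}\omega\wedge\overline\eta$. Define linear forms $a_k$ and $b_y$ on $V$ by
$$
\omega=\sum_{k\geq0}a_k(\omega)\,t^k\,dt\ \text{ near }y_0,\qquad b_y(\omega)=\frac{\omega}{dt}(y)\ \text{ for }y\in G,
$$
and put
$$
A=(a_k)_{0\leq k<d}\colon V\to\CC^d,\qquad B=(b_y)_{y\in G}\colon V\to\CC^G.
$$
The targets carry the standard inner products.

\begin{lemma}\label{lem:forms}
We have $3\leq g\leq d$, and $A$ is injective. The forms $b_y$ are pairwise distinct. Every coordinate of $A$ and of $B$ has norm at most $\sqrt d$.
\end{lemma}
\begin{proof}
Riemann--Hurwitz gives $2g-2\leq d-3$, so no nonzero $\omega$ vanishes to order $d$ at $y_0$.

By our assumption on $G$, the curve $Y_\CC$ covers the smooth plane quartic $x_1^4+x_2^4=2$, with $x_1^4=1+t$ and $x_2^4=1-t$. So $g\geq3$, and $x_1,x_2$ are ratios of elements of $V$. On a hyperelliptic curve such ratios lie in a rational function field, which is impossible here by L\"uroth's theorem. Hence the canonical map of $Y$ is an embedding, and the $b_y$ are distinct.

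Finally, the cover splits over $|t|<1$. If $\omega=\sum c_kt^k\,dt$ on one sheet, then integrating over that sheet gives $\|\omega\|^2\geq\sum|c_k|^2/(k+1)$.
\end{proof}

For $v\in\CC^d$, the differential $(A^*A)^{-1}A^*v$ is the unique $\omega\in V$ minimising $\|A\omega-v\|$. Let $\mathbf A,\mathbf B$ be the matrices of $A,B$ in any basis of $V_\Q$. Then $\mathbf A$ is rational, because $y_0$ is. Solving the same minimisation problem in this basis gives
\begin{equation}\label{eq:theta}
\Theta:=B(A^*A)^{-1}A^*=\mathbf B(\mathbf A^\top\mathbf A)^{-1}\mathbf A^\top.
\end{equation}
We will approximate $\Theta$ using the first expression, and bound its height using the second.

\begin{lemma}\label{lem:label}
For $s\in\Z$, put $(\theta_y)_{y\in G}=\Theta(1,s,\dots,s^{d-1})^\top$. The $\theta_y$ are algebraic, and $\sigma(\theta_y)=\theta_{\sigma(y)}$ for all $\sigma\in\Gamma$. For some $0\leq s\leq d^3$ they are pairwise distinct.
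\end{lemma}
\begin{proof}
By \eqref{eq:theta}, $\theta_y=(\omega/dt)(y)$ for some $\omega\in V_\Q$, which gives the first claim. The map $(A^*A)^{-1}A^*$ is onto $V$, so the rows of $\Theta$ are distinct by Lemma~\ref{lem:forms}. Thus each of the $\binom d2$ differences $\theta_y-\theta_{y'}$ is a nonzero polynomial in $s$ of degree less than $d$.
\end{proof}

\subsection{Approximating differentials}\label{subsec:approx}
We will obtain $\Theta$ from the $d\times d$ matrices $AA^*$ and $BA^*$. Fix $0\leq k<d$, and let $\mathbf e_k$ be the corresponding basis vector of $\CC^d$. By the classical existence theorem for harmonic functions with a prescribed pole \cite[\S II.4]{FK}, there is a complex-valued harmonic function $\Phi$ on $Y(\CC)\setminus\{y_0\}$ such that $\Phi+\bar t^{\,-k-1}$ extends harmonically over $y_0$.

\begin{lemma}\label{lem:dipole}
We have $\partial\Phi=A^*\mathbf e_k$.
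\end{lemma}
\begin{proof}
Since $\partial$ kills the singular part, $\partial\Phi\in V$. For $\omega\in V$, Stokes' theorem gives
$$
\langle\partial\Phi,\omega\rangle=-\frac{i}{2\pi}\lim_{r\to0}\oint_{|t|=r}\Phi\,\overline\omega=\frac{i}{2\pi}\,\overline{\oint t^{-k-1}\omega}=\overline{a_k(\omega)},
$$
where the circles are taken around $y_0$.
\end{proof}

So the $k$-th columns of $AA^*$ and $BA^*$ consist of Taylor coefficients of $\partial\Phi/\partial t$ at the points over $0$. To approximate $\Phi$, we fix an atlas of the sphere that does not depend on $G$.

Choose M\"obius transformations $z_1,\dots,z_m$ over $\Q(i)$, and write $D_j(r)=\{|z_j|<r\}$. We require that the discs $D_j(1)$ cover $\PP^1(\CC)$, and that each of $0,1,-1,\infty$ is the zero of one $z_j$ and lies outside the closure of $D_j(8)$ for all other $j$. The $z_j$ vanishing at $0$ is to be a multiple of $t$. Such an atlas is obtained by taking small discs around the four points and then covering the compact remainder.

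For each pair $j\neq j'$, choose finitely many \emph{test discs} $\{|x|<1\}\subset D_j(4)\cap D_{j'}(4)$, with $x$ an affine function of $t$ over $\Q(i)$, whose halves $\{|x|<\frac12\}$ cover $D_j(2)\cap D_{j'}(2)$.

Let $Y_\alpha$ run through the components of the sets $t^{-1}(D_j(8))$. There are at most $md$ of them. Each is a disc with coordinate $w_\alpha=(z_j/4)^{1/e}$, where $e\leq d$ is its degree over $D_j(8)$. Write $Y_\alpha(r)$ for its part over $D_j(r)$.

Over a test disc for $j,j'$ lie $d$ \emph{test sheets}. Each is contained in one $Y_\alpha$ over $D_j(8)$ and one $Y_\beta$ over $D_{j'}(8)$. Label the sheets by $G$ using fixed paths from $0$. Continuation between test discs, or around the centre of a disc, is then translation by a fixed word in $\gamma_1,\gamma_2$. So the components, the sheets they contain and the branches of $w_\alpha$ on these sheets are read off from $G$ in polynomial time.

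Write $w^{[\nu]}=w^\nu$ for $\nu\geq0$ and $w^{[\nu]}=\bar w^{|\nu|}$ for $\nu<0$. Fourier expansion on circles shows that a harmonic function bounded by $N$ on $|w|<r$ has the form
\begin{equation}\label{eq:cauchy}
\sum_{\nu\in\Z}c_\nu w^{[\nu]},\qquad|c_\nu|\leq Nr^{-|\nu|}.
\end{equation}
Put $\psi_\alpha=-\bar t^{\,-k-1}$ if $y_0\in Y_\alpha$, and $\psi_\alpha=0$ otherwise. Given a precision $n\geq1$, we seek to approximate $\Phi$ on $Y_\alpha$ by $F_\alpha+\psi_\alpha$, where
$$
F_\alpha=\sum_{|\nu|\leq dn}c_{\alpha,\nu}\,w_\alpha^{[\nu]}
$$
has unknown coefficients $\mathbf c=(c_{\alpha,\nu})$. On each test sheet, expand the \emph{mismatch} $(F_\alpha+\psi_\alpha)-(F_\beta+\psi_\beta)$ in the $x^{[\nu]}$. Let $E(\mathbf c)$ be the vector of the coefficients with $|\nu|\leq n$, over all test sheets. Then $E$ is an affine function of $\mathbf c$.

\begin{algorithm}[H]
\caption{\texttt{Approximating a differential}}\label{algo:approx}
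\begin{itemize}
\item \textbf{Input:} The quotient $G$, an index $0\leq k<d$ and a precision $n$.
\item \textbf{Output:} Approximations to the $k$-th columns of $AA^*$ and $BA^*$.
\end{itemize}
\begin{algorithmic}[1]
\STATE Round the coefficients of $E$ to $\Q(i)$, with error at most $2^{-n}$. Call the result $\widetilde E$.
\STATE Minimise $\|\widetilde E(\mathbf c)\|^2+4^{-n}\|\mathbf c\|^2$ by solving the normal equations exactly.
\STATE Return the first $d$ Taylor coefficients of $\partial F_\alpha/\partial t$ at $y_0$, and the values of $\partial F_\alpha/\partial t$ at all $y\in G$. In each case $Y_\alpha$ is the component containing the point.
\end{algorithmic}
\end{algorithm}

\subsection{Computing the Galois action}
By Lemma~\ref{lem:label}, the polynomial $P_s=\prod_{y\in G}(x-\theta_y)$ has rational coefficients. When it is squarefree, the action of $\Gamma$ on its roots is the action on $G$. This gives the following algorithm.

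\begin{algorithm}[H]
\caption{\texttt{Computing the Galois action on a stable quotient}}\label{algo:core}
\begin{itemize}
\item \textbf{Input:} The quotient $G$.
\item \textbf{Output:} The action of $\Gamma$ on $G$.
\end{itemize}
\begin{algorithmic}[1]
\STATE Approximate $\Theta$ by $BA^*(AA^*+\epsilon)^{-1}$ for a small $\epsilon>0$, using Algorithm~\ref{algo:approx}.
\STATE For $s=0,\dots,d^3$, approximate the $\theta_y$ and recover the coefficients of $P_s$ by continued fractions. Stop when $P_s$ is squarefree.
\STATE Compute the splitting field of $P_s$ and its automorphisms. Match the roots with the approximations to the $\theta_y$, and return the resulting permutations of $G$.
\end{algorithmic}
\end{algorithm}

\section{The trivialising cover}\label{sec:cover}

We apply Theorem~\ref{thm:core} to the cover that trivialises both a sheaf and all of its torsors.

\begin{lemma}\label{lem:cocycle}
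Let $\cF$ be a sheaf system on $U$ whose stalk $\cF_0$ at $0$ is tractable. Then $\HH^1(U,\cF)$ is tractable.
\end{lemma}
\begin{proof}
Let $r$ be the rank of $\cF_0$. For almost all $\ell$ we have $M:=\cF_0/\ell\cF_0=\FF_\ell^r$, and $\gamma_1,\gamma_2$ act on $M$ by reductions of fixed integer matrices. Since $\Pi$ is free, $c\mapsto(c(\gamma_1),c(\gamma_2))$ identifies the space $Z^1$ of cocycles $\Pi\to M$ with $M^2$. By the cocycle relation,
$$
\gamma\cdot(v,c)=(\gamma v+c(\gamma),\,c)
$$
is a linear action of $\Pi$ on $M\oplus Z^1$. Let $G\subset\mathrm{GL}_{3r}(\FF_\ell)$ be its image. It has two known generators and at most $\ell^{9r^2}$ elements, so it can be listed in time $\poly(\ell)$. Every cocycle factors through $G$, and $c(\gamma)$ is the first component of $\gamma\cdot(0,c)$.

The kernel of $\Pi\to G$ consists of the elements that act trivially on $M$ and on which all cocycles vanish. It is preserved by $\Gamma$, because $M$ is a $\Pi\rtimes\Gamma$-module and $\Gamma$ permutes the cocycles by \eqref{eq:action}. So Theorem~\ref{thm:core} computes the action of $\Gamma$ on $G$ in time $\poly(\ell)$.

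Put the actions on $G$ and on $M$ over a common field. Formula \eqref{eq:action}, evaluated at $\gamma_1$ and $\gamma_2$, gives the action on $Z^1$ and hence on $\HH^1(\Pi,M)$. A fixed basis of $\HH^1(U(\CC),\cF)$ modulo torsion is represented by fixed elements of $\cF_0^2$, so linear algebra gives the action in that basis.
\end{proof}

\begin{theorem}\label{thm:curve}
\leavevmode
\begin{itemize}
\item[(a)] If $\cF$ is a tractable sheaf system on a smooth curve $C$, then $\HH^0(C,\cF)$ and $\HH^1(C,\cF)$ are tractable.
\item[(b)] If $f\colon W\to W'$ is a curve fibration and $\cF$ is a tractable sheaf system on $W$, then every $\RR^if_*\cF$ is tractable.
\end{itemize}
\end{theorem}
\begin{proof}
If a finite set $Z$ meets every component of $C$, then $\HH^0(C,\cF)$ injects into $\HH^0(Z,\cF)$. Next take a dense open $C'\subset C$ and a finite \'etale map $\beta\colon C'\to U$, by Theorem~\ref{thm:belyi}. On each complex component, $\pi_1(C')$ surjects onto $\pi_1(C)$. Hence restriction is an injection
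$$
\HH^1(C,\cF)\hookrightarrow\HH^1(C',\cF)=\HH^1(U,\beta_*\cF).
$$
The stalk of $\beta_*\cF$ at $0$ is $\HH^0(\beta^{-1}(0),\cF)$, which is tractable. Now (a) follows from Lemmas~\ref{lem:cocycle} and~\ref{lem:closure}, and (b) follows from (a) and \eqref{eq:stalk}.
\end{proof}

\section{Main theorem}\label{sec:main}

\begin{theorem}\label{thm:main}
Fix a smooth, projective, geometrically integral surface $\cX$ over a number field $K$. There are deterministic algorithms for the following tasks.
\begin{itemize}
\item[(i)] Given a prime $\ell$, compute the $\Gal(\overline K/K)$-modules $\HH^i(\cX_{\overline K},\mu_\ell)$, for $0\leq i\leq4$, in time $\poly(\ell)$.
\item[(ii)] Given a prime $\mathfrak p\subset\cO_K$ of good reduction, with reduction $X/\FF_q$, compute $Z(X/\FF_q,T)$ and $\#X(\FF_q)$ in time $\poly(\log q)$.
\end{itemize}
\end{theorem}
\begin{proof}
Let $S$ be $\cX$ regarded as a variety over $\Q$, so that $S(\CC)$ is the disjoint union of the conjugates of $\cX$. We show that every $\HH^i(S)$ is tractable, using Lemma~\ref{lem:closure} throughout.

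Let $C\subset S$ be a smooth hyperplane section of $\cX$. Choose a dense open $W\subset S\setminus C$ with a curve fibration $f\colon W\to W'\subset\mathbb A^1$. Let $D$ be the normalisation of the union of the curves in $S\setminus W$.

The group $\Gamma$ acts on $\HH^0(S)$ and $\HH^0(D)$ by permuting fixed finite sets, so these systems are tractable. By Poincar\'e duality, so are $\HH^4(S)$ and $\HH^2(D)$. By the weak Lefschetz theorem $\HH^1(S)$ injects into $\HH^1(C)$, which is tractable by Theorem~\ref{thm:curve}(a). Duality then gives $\HH^3(S)$.

Both $W'(\CC)$ and the fibres of $f$ have the homotopy type of graphs. So the Leray spectral sequence gives
$$
\HH^2(W)=\HH^1(W',\RR^1f_*\Z),
$$
which is tractable by parts (b) and (a) of Theorem~\ref{thm:curve}. It now suffices to show that
$$
\HH^2(S)\longrightarrow\HH^2(W)\oplus\HH^2(D)
$$
is injective after tensoring with $\Q$. A class $x$ that vanishes on $W$ is a linear combination of the classes of the complex curves in $S\setminus W$. If it also vanishes on $D$, it is orthogonal to each of these curves. Then $x^2=x\cdot C=0$ on each component of $S(\CC)$, and $x=0$ by the Hodge index theorem.

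The component of $S(\CC)$ belonging to the given embedding of $K$ defines a fixed direct summand of $\HH^i(S)$. For almost all $\ell$, its reduction is the $\Gal(\overline K/K)$-module $\HH^i(\cX_{\overline K},\FF_\ell)$. Twisting by the cyclotomic character gives coefficients $\mu_\ell$. The answers for the finitely many remaining $\ell$ are stored in a table. This proves (i). Part (ii) is deduced from it in Appendix~\ref{app:zeta}.
\end{proof}

\section{Complexity analyses}\label{sec:comp}

We now complete the proof of Theorem~\ref{thm:core}, with the notation of Section~\ref{sec:sub}. All polynomial bounds in this section are absolute.

\subsection{Height bounds}
We use two general facts about curves over number fields. The first is a form of the semistable reduction theorem.

\begin{theorem}\label{thm:ss}
There are a number field $L$ and a projective semistable model $\cY$ of $Y_L$ over $\cO_L$ such that $t$ extends to a morphism $\cY\to\PP^1_{\cO_L}$.
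\end{theorem}
\begin{proof}
Apply \cite[Theorem 2.3]{Liu} to the normalisation of $\PP^1_\Z$ in $\Q(Y)$.
\end{proof}

Let $\Lambda\subset V_\Q\otimes L$ be the module of global sections of the relative dualising sheaf of $\cY$. On the smooth locus this sheaf is $\Omega^1_{\cY/\cO_L}$. Enlarging $L$, we may assume that the points over $t=0$ are $L$-rational and that $\bigwedge^g\Lambda$ is free, with generator $\Omega$. The field $L$ is never computed, and its degree will not matter.

\begin{theorem}[Bost]\label{thm:bost}
We have $\displaystyle\frac1{[L:\Q]}\sum_{\tau\colon L\to\CC}\log\|\tau(\Omega)\|\leq2g$, where the norm is that of $\bigwedge^gV$.
\end{theorem}
\begin{proof}
The left side is minus the stable Faltings height of the Jacobian of $Y$, normalised as in \cite{GR}. The height of any abelian variety of dimension $g$ is at least $-g\log2\pi$. See \cite[Corollaire 8.4]{GR}.
\end{proof}

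\begin{lemma}\label{lem:integral}
Let $\Delta=(d!)^{d+1}$. If $\lambda$ is a coordinate of $A$ or of $B$, then $\Delta\lambda(\Lambda)\subset\cO_L$.
\end{lemma}
\begin{proof}
Let $R$ be the integral closure of $\cO_L[t]$ in $L(Y)$. It is the intersection of its localisations at primes of height one. Each such prime lies over a height one prime of $\cO_L[t]$. By properness of $\cY$, each localisation is therefore the local ring of $\cY$ at a point $\xi$ of one of two kinds: a closed point of $Y_L$ with $t\neq\infty$, or the generic point of a component of a closed fibre on which $t$ is nonconstant. In both cases $\cY$ is smooth over $\cO_L$ at $\xi$. We claim that the vector field
$$
\delta=d!\,(1-t^2)\,\partial_t
$$
is regular at $\xi$. For the first kind this holds because $dt$ vanishes only over $t=\pm1$, and there to lower order than $1-t^2$.

For the second kind, choose a smooth closed point of the component at which $t$ is regular. The completed local ring there is $\cO'[[u]]$, where $du$ generates $\Omega^1_{\cY/\cO_L}$ and $\cO'$ is unramified over a completion of $\cO_L$, with uniformiser $\varpi$. Write $t=\sum c_\nu u^\nu$. The restriction of $t$ to the component has degree at most $d$, so its ramification index $e$ at the chosen point is at most $d$. The coefficient $c_e$ is a unit, and $ec_e$ is a coefficient of $dt/du$. Hence every power of $\varpi$ that divides $dt/du$ divides $e$, and so divides $d!$. This proves the claim.

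It follows that $\delta(R)\subset R$, and that $d!\,(1-t^2)\,\omega/dt\in R$ for $\omega\in\Lambda$. By induction on $k$,
$$
(d!)^{k+1}\,\partial_t^k(\omega/dt)\in R[(1-t^2)^{-1}].
$$
Elements of this ring take integral values at the points over $t=0$. So $d!\,b_y(\omega)$ and $(d!)^{k+1}k!\,a_k(\omega)$ lie in $\cO_L$.
\end{proof}

Let $h$ be the absolute logarithmic Weil height.

\begin{lemma}\label{lem:height}
The entries of $\Theta$ have height at most $\poly(d)$. The least singular value $\varsigma$ of $A$ is at least $2^{-\poly(d)}$.
\end{lemma}
\begin{proof}
Choose $g$ independent coordinates of $A$, and let $\omega_1,\dots,\omega_g$ be the dual basis of $V_\Q$. Put $\Omega_0=\omega_1\wedge\dots\wedge\omega_g$ and write $\Omega=\rho\,\Omega_0$ with $\rho\in L^\times$. For any coordinates $\lambda_1,\dots,\lambda_g$ of $A$ or $B$, Lemma~\ref{lem:integral} shows that
$$
x=\Delta^g(\lambda_1\wedge\dots\wedge\lambda_g)(\Omega)
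$$
is an algebraic integer. Galois conjugation fixes the $a_k$ and permutes the $b_y$. So Lemma~\ref{lem:forms} and Hadamard's inequality give $|\tau(x)|\leq(\Delta\sqrt d)^g\|\tau(\Omega)\|$ for every $\tau\colon L\to\CC$.

The chosen coordinates give $x_0=\Delta^g\rho$. Replacing the $j$-th of them by any coordinate $\lambda$ gives $x_1=\Delta^g\rho\,\lambda(\omega_j)$. Both are integral, so Theorem~\ref{thm:bost} yields
$$
h(\lambda(\omega_j))=h(x_1/x_0)\leq\frac1{[L:\Q]}\sum_\tau\log\max(|\tau(x_0)|,|\tau(x_1)|)\leq g\log(\Delta\sqrt d)+2g.
$$
Thus in this basis the entries of $\mathbf A$ and $\mathbf B$ have height at most $\poly(d)$. For an integer polynomial $Q$ whose coefficients have absolute sum $\|Q\|_1$, one has
\begin{equation}\label{eq:heights}
h(Q(u_1,\dots,u_N))\leq\log\|Q\|_1+\deg Q\cdot\sum_jh(u_j).
\end{equation}
The first claim follows from this inequality, \eqref{eq:theta} and Cramer's rule.

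The norm of the nonzero algebraic integer $\Delta^g\rho$ has absolute value at least $1$. So Theorem~\ref{thm:bost} also gives $\log\|\Omega_0\|\leq g\log\Delta+2g$. The product of the $g$ singular values of $A$ is $\|(\bigwedge^gA)\Omega_0\|/\|\Omega_0\|$. This is at least $1/\|\Omega_0\|$, since one maximal minor of $\mathbf A$ equals $1$. Each singular value is at most $\|A\|\leq d$, and therefore $\varsigma\geq d^{-g}/\|\Omega_0\|$.
\end{proof}

\subsection{Algorithm~\ref{algo:approx}}
Harmonic functions that nearly agree on overlaps are nearly constant.

\begin{lemma}\label{lem:harnack}
Let $\epsilon>0$, and let $u_\alpha$ be bounded harmonic functions on the $Y_\alpha(2)$ with $|u_\alpha-u_\beta|\leq\epsilon$ on $Y_\alpha(2)\cap Y_\beta(2)$. Then there is a constant $\mu$ such that $|u_\alpha-\mu|\leq2(32d^2)^{md}\epsilon$ on $Y_\alpha(1)$ for all $\alpha$.
\end{lemma}
\begin{proof}
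At the cost of the factor $2$, we may assume that the $u_\alpha$ are real. Let $\mu$ be the supremum of all their values, and put $v_\alpha=\mu-u_\alpha\geq0$. The radii of the concentric discs $Y_\alpha(1)\subset Y_\alpha(2)$ have ratio $2^{-1/e}\leq1-\frac1{2d}$. So Harnack's inequality gives
$$
\sup_{Y_\alpha(1)}v_\alpha\leq16d^2\inf_{Y_\alpha(1)}v_\alpha.
$$
Some $v_\beta$ is at most $\epsilon$ at some point. That point lies in some $Y_\alpha(1)$, and $v_\alpha\leq2\epsilon$ there. Hence $v_\alpha\leq32d^2\epsilon$ on $Y_\alpha(1)$. In the same way, if $v_\alpha\leq\eta$ on $Y_\alpha(1)$ with $\eta\geq\epsilon$, then $v_\beta\leq32d^2\eta$ on every $Y_\beta(1)$ that meets $Y_\alpha(1)$. These sets form an open cover of the connected space $Y(\CC)$, and there are at most $md$ of them.
\end{proof}

Write $x\ll y$ for $|x|\leq2^{\poly(d)}\poly(n)\,y$. All vectors below have $\poly(d,n)$ entries, so the choice of norm does not affect such estimates.

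\begin{lemma}\label{lem:approx}
Algorithm~\ref{algo:approx} runs in time $\poly(d,n)$, and its error is $\ll2^{-n}$.
\end{lemma}
\begin{proof}
The coefficients of $E$ come from the Taylor expansions in $x$ of $(z_j/4)^{\nu/e}$ and $t^{-k-1}$, and from their conjugates. The binomial series gives them to $n$ bits in polynomial time. The normal equations are a nonsingular linear system of polynomial size over $\Q(i)$. This proves the time bound. We bound the error in three steps.

\emph{The exact solution is bounded.} The function $\varphi_\alpha=\Phi-\psi_\alpha$ is harmonic on $Y_\alpha$. Overlaps of distinct components stay a fixed distance from $t=0$, so on them $\varphi_\alpha-\varphi_\beta=\psi_\beta-\psi_\alpha\ll1$. By Lemma~\ref{lem:harnack}, after subtracting a constant from $\Phi$ we have $\varphi_\alpha\ll1$ on $Y_\alpha(1)$. Since the $Y_\beta(1)$ cover $Y(\CC)$, it follows that $\varphi_\alpha\ll1$ on all of $Y_\alpha$. Note that the mismatch on a test sheet equals
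\begin{equation}\label{eq:mismatch}
(F_\alpha-\varphi_\alpha)-(F_\beta-\varphi_\beta).
\end{equation}

\emph{The minimum is small.} In the coordinate $w_\alpha$, the disc $Y_\alpha$ has radius $2^{1/e}\geq2^{1/d}$, and $Y_\alpha(4)$ has radius $1$. By \eqref{eq:cauchy}, the $\nu$-th coefficient of $\varphi_\alpha$ is $\ll2^{-|\nu|/d}$. Take for $F_\alpha$ the truncation of $\varphi_\alpha$ to $|\nu|\leq dn$. Then $\mathbf c\ll1$, and $F_\alpha-\varphi_\alpha\ll2^{-n}$ on $Y_\alpha(4)$. By \eqref{eq:mismatch} and \eqref{eq:cauchy}, $E(\mathbf c)\ll2^{-n}$, and so $\widetilde E(\mathbf c)\ll2^{-n}$. Thus the minimum in Step 2 is $\ll4^{-n}$.

\emph{The minimiser is close to the exact solution.} Now let $\mathbf c$ be the minimiser. By the previous step, $\mathbf c\ll1$ and $\widetilde E(\mathbf c)\ll2^{-n}$, whence $E(\mathbf c)\ll2^{-n}$. The bound on $\mathbf c$ shows that each mismatch is $\ll1$ on $|x|<1$. By \eqref{eq:cauchy}, its terms with $|\nu|>n$ contribute $\ll2^{-n}$ on $|x|<\frac12$. So do its other terms, by the bound on $E(\mathbf c)$. Therefore \eqref{eq:mismatch} is $\ll2^{-n}$ on $Y_\alpha(2)\cap Y_\beta(2)$.

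Lemma~\ref{lem:harnack} now gives a constant $\mu$ with $F_\alpha-\varphi_\alpha-\mu\ll2^{-n}$ on $Y_\alpha(1)$. By \eqref{eq:cauchy}, at each point over $0$ the coefficients of $t,\dots,t^d$ in $F_\alpha$ and $\varphi_\alpha$ differ by $\ll2^{-n}$. This finishes the proof, since $\partial\varphi_\alpha=A^*\mathbf e_k$ by Lemma~\ref{lem:dipole}.
\end{proof}

\subsection{Algorithm~\ref{algo:core}}
The next lemma completes the proof of Theorem~\ref{thm:core}.

\begin{lemma}
Algorithm~\ref{algo:core} can be carried out in time $\poly(d)$.
\end{lemma}
\begin{proof}
\leavevmode
\begin{itemize}
\item Step 1: The singular value decomposition of $A$ gives
$$
\|\Theta-BA^*(AA^*+\epsilon)^{-1}\|\leq\|B\|\,\epsilon\,\varsigma^{-3}.
$$
We also have $\|A\|,\|B\|\leq d$ and $\|(AA^*+\epsilon)^{-1}\|\leq1/\epsilon$. By Lemmas~\ref{lem:height} and~\ref{lem:approx}, we obtain $\Theta$ to within $2^{-N}$ by taking $\log(1/\epsilon)$, and then $n$, polynomial in $d$ and $N$. This takes time $\poly(d,N)$.

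\item Step 2: By Lemma~\ref{lem:height} and \eqref{eq:heights}, the coefficients of $P_s$ are rational numbers whose numerators and denominators are at most $2^{\poly(d)}$. Also $|\theta_y|\leq2^{\poly(d)}$, since $\|\Theta\|\leq d/\varsigma$. So $N=\poly(d)$ suffices to recover $P_s$. By Lemma~\ref{lem:label}, some $P_s$ is squarefree.

\item Step 3: The Galois group of this $P_s$ acts faithfully on $G$ by group automorphisms. Since $G$ has two generators, the Galois group has order at most $d^2$. So Theorem~\ref{thm:landau} applies in time $\poly(d)$. The roots of a squarefree rational polynomial of bit size $\poly(d)$ are at least $2^{-\poly(d)}$ apart, so $N=\poly(d)$ also suffices for the matching.\qedhere
\end{itemize}
\end{proof}

\section{Conclusion}
The algorithm has a single arithmetic component, Theorem~\ref{thm:core}, which does not depend on the surface. The surface enters only through fixed integer matrices and fixed finite Galois sets. We have not tried to make the exponent small. It grows with the ranks of the sheaves involved, and Belyi's construction can make these very large. The method therefore gives no polynomial bound when the surface is part of the input.

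\begin{thebibliography}{KMSV14}

\bibitem[Bel80]{Belyi}
G.~V. Belyi, On Galois extensions of a maximal cyclotomic field, \emph{Math. USSR Izv.} 14 (1980), 247--256.

\bibitem[BL94]{BL}
J.~A. Buchmann and H.~W. Lenstra, Jr., Approximating rings of integers in number fields, \emph{J. Th\'eor. Nombres Bordeaux} 6 (1994), 221--260.

\bibitem[CE11]{CE}
J.-M. Couveignes and B. Edixhoven (eds.), \emph{Computational aspects of modular forms and Galois representations}, Princeton University Press, 2011.

\bibitem[Del74]{Deligne}
P. Deligne, La conjecture de Weil I, \emph{Publ. Math. IH\'ES} 43 (1974), 273--307.

\bibitem[Del77]{SGA45}
P. Deligne, \emph{Cohomologie \'etale} (SGA $4\frac12$), Lecture Notes in Math. 569, Springer, 1977.

\bibitem[EdJS10]{EdJS}
B. Edixhoven, R. de Jong and J. Schepers, Covers of surfaces with fixed branch locus, \emph{Internat. J. Math.} 21 (2010), 859--874.

\bibitem[FK92]{FK}
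H.~M. Farkas and I. Kra, \emph{Riemann surfaces}, 2nd ed., Springer, 1992.

\bibitem[GR14]{GR}
\'E. Gaudron and G. R\'emond, Th\'eor\`eme des p\'eriodes et degr\'es minimaux d'isog\'enies, \emph{Comment. Math. Helv.} 89 (2014), 343--403.

\bibitem[Jav14]{Jav}
A. Javanpeykar, Polynomial bounds for Arakelov invariants of Belyi curves, with an appendix by P. Bruin, \emph{Algebra Number Theory} 8 (2014), 89--140.

\bibitem[KMSV14]{KMSV}
M. Klug, M. Musty, S. Schiavone and J. Voight, Numerical calculation of three-point branched covers of the projective line, \emph{LMS J. Comput. Math.} 17 (2014), 379--430.

\bibitem[Lan85]{Landau}
S. Landau, Factoring polynomials over algebraic number fields, \emph{SIAM J. Comput.} 14 (1985), 184--195.

\bibitem[Len92]{Lenstra}
H.~W. Lenstra, Jr., Algorithms in algebraic number theory, \emph{Bull. Amer. Math. Soc.} 26 (1992), 211--244.

\bibitem[Lev22]{Lev}
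C. Levrat, \emph{Calcul effectif de la cohomologie des faisceaux constructibles sur le site \'etale d'une courbe}, thesis, Sorbonne Universit\'e, 2022, arXiv:2209.10221.

\bibitem[Liu06]{Liu}
Q. Liu, Stable reduction of finite covers of curves, \emph{Compos. Math.} 142 (2006), 101--118.

\bibitem[MO15]{MO}
D. Madore and F. Orgogozo, Calculabilit\'e de la cohomologie \'etale modulo $\ell$, \emph{Algebra Number Theory} 9 (2015), 1647--1739.

\bibitem[NO24]{NO}
M. Nahon and \'E. Oudet, Computation of harmonic functions on higher genus surfaces, arXiv:2410.06763.

\bibitem[Pil90]{Pila}
J. Pila, Frobenius maps of abelian varieties and finding roots of unity in finite fields, \emph{Math. Comp.} 55 (1990), 745--763.

\bibitem[PTvL15]{PTvL}
B. Poonen, D. Testa and R. van Luijk, Computing N\'eron--Severi groups and cycle class groups, \emph{Compos. Math.} 151 (2015), 713--734.

\bibitem[Sch85]{Schoof}
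R. Schoof, Elliptic curves over finite fields and the computation of square roots mod $p$, \emph{Math. Comp.} 44 (1985), 483--494.

\bibitem[Ser12]{Serre}
J.-P. Serre, \emph{Lectures on $N_X(p)$}, CRC Press, 2012.

\bibitem[SGA4]{SGA4}
M. Artin, A. Grothendieck and J.-L. Verdier, \emph{Th\'eorie des topos et cohomologie \'etale des sch\'emas}, tome~3, Lecture Notes in Math. 305, Springer, 1973.

\bibitem[SV25]{SV}
N. Saxena and M. Venkatesh, Counting points on surfaces in polynomial time, arXiv preprint, November 2025.

\end{thebibliography}

\appendix

\section{Recovering zeta}\label{app:zeta}

We deduce part (ii) of Theorem~\ref{thm:main} from part (i), by Schoof's method.

\begin{lemma}\label{lem:frob}
Let $L/K$ be a Galois extension, given with its automorphisms, and let $\mathfrak p\subset\cO_K$ be a prime of norm $q$. An arithmetic Frobenius element at some prime of $L$ above $\mathfrak p$ can be found in time polynomial in $\log q$ and the size of the description of $L$.
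\end{lemma}
\begin{proof}
Let $p$ be the residue characteristic. An order of $L$ that is maximal at $p$ can be computed in deterministic polynomial time \cite{BL}. This gives the $\FF_p$-algebra $\cO_L/\mathfrak p\cO_L$ with its Galois action. For each $\sigma\in\Gal(L/K)$, form the ideal generated by the elements $\sigma(b)-b^q$, where $b$ runs through an $\FF_p$-basis. The map $b\mapsto\sigma(b)-b^q$ is $\FF_p$-linear. So this ideal is proper exactly when $\sigma$ is congruent to the $q$-th power map modulo some prime above $\mathfrak p$. Properness is decided by linear algebra.
\end{proof}

For $\ell\neq p$, smooth and proper base change shows that $\HH^i(\cX_{\overline K},\Z_\ell)$ is unramified at $\mathfrak p$ and identifies it with $\HH^i(X_{\overline{\FF}_q},\Z_\ell)$. These groups are torsion-free for all $\ell$ outside a finite set depending only on $\cX$. For such $\ell$ and an arithmetic Frobenius element $\sigma$,
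$$
P_i(T)\equiv\det\big(1-T\sigma^{-1}\mid\HH^i(\cX_{\overline K},\FF_\ell)\big)\pmod\ell.
$$
After undoing the twist in Theorem~\ref{thm:main}(i), Lemma~\ref{lem:frob} gives the right side in time $\poly(\ell,\log q)$.

By \cite{Deligne}, $P_i$ has integer coefficients independent of $\ell$, and its reciprocal roots have absolute value $q^{i/2}$. Its degree is a fixed Betti number, so its coefficients are at most $q^{O(1)}$. By Chebyshev's estimate, the admissible primes $\ell=O(\log q)$ have product more than twice this bound. The Chinese remainder theorem gives each $P_i$, and hence the zeta function. Its coefficient of $T$ is $\#X(\FF_q)$.

\section{Higher dimensions}\label{app:higher}

Counting points needs only the alternating sum of the cohomology groups, and for this Theorem~\ref{thm:curve}(b) can be iterated.

\begin{theorem}
Let $\mathcal W$ be a fixed scheme of finite type over $\Z$. Given a prime $p$, the number $\#\mathcal W(\FF_p)$ can be computed deterministically in time $\poly(\log p)$.
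\end{theorem}
\begin{proof}
Call $W$ a \emph{tower} if $W=W_n$ for a sequence of curve fibrations $f_j\colon W_j\to W_{j-1}$ with $W_0$ of dimension zero. By Section~\ref{subsec:fib} and induction on the dimension, every integral variety has a dense open subset that is a tower. So the reduced generic fibre of $\mathcal W$ is a finite disjoint union of locally closed towers. Point counts are additive, and finitely many $p$ can be tabulated. We may therefore assume that the generic fibre is a tower $W$ of dimension $n$.

Fix a smooth compactification of $W$ with strict normal crossings boundary. Discard the finitely many $p$ at which it does not extend to such a compactification of $\mathcal W$. Let $\ell\neq p$. Smooth and proper base change, applied to the compactification and its closed boundary strata, shows that $\HH^i_c(W_{\Qb},\FF_\ell)$ is unramified at $p$ and agrees with the compactly supported cohomology of the reduction. The trace formula modulo $\ell$ \cite{SGA45} and Poincar\'e duality give
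$$
\#\mathcal W(\FF_p)\equiv p^n\sum_i(-1)^i\,\mathrm{tr}\big(\sigma\mid\HH^i(W_{\Qb},\FF_\ell)\big)\pmod\ell
$$
for any arithmetic Frobenius element $\sigma\in\Gamma$ at $p$. By the Leray spectral sequences, the sum equals
$$
\sum_{i_1,\dots,i_n\in\{0,1\}}(-1)^{i_1+\dots+i_n}\,\mathrm{tr}\big(\sigma\mid\HH^0(W_{0,\Qb},\RR^{i_1}f_{1*}\cdots\RR^{i_n}f_{n*}\FF_\ell)\big).
$$
For almost all $\ell$, these $2^n$ modules are the reductions of tractable systems, by Theorem~\ref{thm:curve}(b). Put them over a common field and apply Lemma~\ref{lem:frob} with $K=\Q$. This gives the count modulo $\ell$ in time $\poly(\ell,\log p)$. The count is $O(p^n)$, so the primes $\ell=O(\log p)$ determine it.
\end{proof}

\end{document}
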